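# Polylog-time Algorithms for the Randomized $k$-Server Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for the $k$-server problem whose competitive ratio and expected amortized time per request are both polylogarithmic. Previous algorithms with a polylogarithmic ratio need polynomial time per request. On hierarchically separated trees, our algorithm is $O(\log^2 k)$-competitive, which matches the best known ratio. On any $n$-point metric with aspect ratio $\Delta$, it is $O(\log^2 k\log n)$-competitive and, after polynomial preprocessing, serves $T$ requests in expected time $T\cdot\operatorname{polylog}(n,\min\{T,\Delta\})$. The algorithm has two parts. The first maintains a fractional solution by a local rule: a tree node whose children hold too much server mass collects rent from them. The second rounds this solution with exponential clocks that are drawn once. It loses only a constant factor and stores a single server configuration.

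## 1 Introduction

Consider a service that dispatches $k$ vehicles to calls arriving at $n$ locations. Each call must be answered before the next one is known, and the operator wants the total distance traveled to be close to the best possible in hindsight. This is the *$k$-server problem* [15]. We are interested in algorithms that are *competitive*, with cost within a polylogarithmic factor of the optimum, and also *fast*, choosing a vehicle in much less time than it takes to list the fleet.

Competitiveness alone is well understood. The optimal deterministic ratio is $k$ [10, 15]. Bansal et al. [1] obtained the first polylogarithmic randomized ratio. Bubeck et al. [5] improved it to $O(\log^2k)$ on *hierarchically separated trees* (HSTs), and hence to $O(\log^2k\log n)$ on general metrics. A recent preprint of OpenAI [17] proves $O(\log^2 k)$ on every metric, matching the worst-case lower bound [4].

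Much less is known about running time. The algorithm of [5] is a continuous-time flow, and its discrete version [6] solves a convex program for each request. Coester and Cosson [9] gave the first polynomial-time algorithm with a polylogarithmic ratio, namely $O(\log^2k)$ on HSTs and $O(\log^2k\log n)$ in general. A companion [18] to [17] attains $O(\log^2k)$ in polynomial time per request, with an additive constant that may be enormous. Faster algorithms are known for weaker guarantees or simpler metrics. The $k$-competitive algorithm for trees [8] runs in time $O(k\log k)$ per request [14], and optimal randomized paging runs in time $O(\log k)$ [3].

Two obstacles stand between the algorithm of [9] and sublinear time. First, each request solves an optimization problem over the whole tree. Second, the rounding maintains a distribution over $O(k^2)$ server configurations.

We remove both obstacles. On an HST of depth $D$, we obtain the ratio $O(\min\{D,\log k\}\log k)$ in expected amortized time $O(D^4\log k\log n)$ per request (Theorem 5). On general metrics, we obtain the ratio $O(\log^2k\log n)$, with total time nearly linear in the number of requests regardless of the aspect ratio (Theorem 6). Thus we keep the ratios of [9] and reduce the amortized time per request from polynomial to polylogarithmic. To our knowledge, no earlier algorithm for HSTs or general metrics has both a polylogarithmic ratio and polylogarithmic time per request.

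Our fractional algorithm stores *credit* in the tree. Requests add credit, and a local rule moves it from children to parents. The same conservation properties bound both time and cost. Credit moves only upward, which limits the number of updates. Weighted server movement is nearly conserved on the way up, which reduces the competitive analysis to an inequality at the root.

Several ingredients come from earlier work. From Bubeck et al. [5] we take the use of a sorted list of variables at each node, the extra half server, and the idea of weighting movement by the logarithm of server mass. Credit and rent come from Young's caching algorithm [19], and the exponential relation between rent and evicted mass comes from Bansal et al. [2]. Dudík et al. [11] keep separate exponential weights at each level of a tree and restore their coherence by local updates, in order to run prediction markets in logarithmic time. Our smoothing step is a form of hysteresis, which [9] uses for discretization. Our rounding sends each subtree mass to an adjacent integer, as in [1], and uses exponential clocks, as in [7]. Naor et al. [16] round fractional paging with fixed shared randomness at a loss of $O(\log k)$. Apart from the tree embedding of [12], our proofs are self-contained.

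## 2 Formal Setting

We first recall the problem, and then describe server configurations on trees. We write $s^+=\max\{s,0\}$ and $s^-=\max\{-s,0\}$.

### 2.1 The $k$-Server Problem

There are $k$ servers in a metric space with $n$ points, where $2\le k<n$. Requests $r_1,\dots,r_T$ arrive one at a time, and the algorithm must move a server to each. Its *cost* is the total distance moved. The sequence is fixed in advance, but neither the sequence nor its length is known to the algorithm.

Let $\mathrm{OPT}$ be the minimum offline cost, where we let the offline solution choose its initial positions. An algorithm is *$c$-competitive* if its expected cost is at most $c\cdot\mathrm{OPT}$ plus a constant independent of the requests.

### 2.2 Hierarchically Separated Trees

An *HST of depth $D$* is a rooted tree whose leaves all have depth $D\ge1$. Let $h(v)$ be the height of node $v$, let $\mathrm{par}(v)$ be its parent and $\mathrm{ch}(v)$ its set of children, and put $w_v=8^{h(v)}$. The edge from $v$ to its parent has length $w_v$. The points of the metric are the leaves.

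The constant 8 is no restriction. Any ultrametric with distances in $[1,\Delta]$ is within a constant factor of such a tree with $8^D=O(\Delta)$. The nodes of height $h$ are the classes of points at distance less than $8^h$.

A nonnegative vector $z$ indexed by nodes is *coherent* if
$$z_u\ge\sum_{v\in\mathrm{ch}(u)}z_v\qquad\text{for every inner node }u.$$
We interpret $z_u$ as the server mass in the subtree of $u$, allowing mass to wait at inner nodes. Movement is measured by $\|z-z'\|=\sum_{v\ne\mathit{root}}w_v|z_v-z'_v|$. Let $\Lambda=k8^D$. Every coherent $z$ with $z_{\mathit{root}}=k$ has total mass at most $k$ at each height, so
$$\|z\|\le\Lambda,\qquad \sum_{u\text{ inner}}\frac{w_u}{8}z_u\le\Lambda. \tag{1}$$

Running times refer to a word RAM with words of $O(D+\log n)$ bits, enough to hold a node name and a distance. We do not assume real arithmetic.

## 3 A Polylog-time Fractional Algorithm

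We define a data structure, called a *credit tree*, and show how it serves requests fractionally. We then smooth its output so that the competitive ratio does not depend on the depth. Everything in this section is deterministic. Complete proofs appear in Appendix A.

### 3.1 A Credit Tree

Let $\varepsilon$ be the largest power of two not exceeding $1/(20D)$, and set
$$\lambda=2\lceil\log_2(2k+1)\rceil,\qquad \lambda_v=\lambda+\varepsilon h(v),\qquad L=\lambda+3,\qquad B=L/\varepsilon=O(D\log k).$$

We convert credit into mass with a continuous, piecewise linear approximation $y:[0,L]\to(0,1]$ of $e^{-s}$. It satisfies
$$y(0)=1,\qquad (1-2\varepsilon)\,y\le -y'\le y \tag{2}$$
away from its breakpoints. Appendix A.1 constructs such a function that can be evaluated exactly in constant time. By (2), for $0\le s\le s'\le L$,
$$e^{-(s'-s)}\,y(s)\le y(s')\le e^{-0.9(s'-s)}\,y(s),\qquad 1-y(s)\le s. \tag{3}$$
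In particular, $y(\lambda)\le1/(2k+1)$.

**Definition 1 (Credit Tree).** A *credit tree* assigns to each non-root node $v$ a sequence of *tokens* with credits
$$Lw_v\ge a_{v,1}\ge a_{v,2}\ge\dots\ge0,$$
of which finitely many are positive. The *mass* of $v$ is
$$x_v=\sum_j\bigl(1-y(a_{v,j}/w_v)\bigr).$$
We set $x_{\mathit{root}}=k$ and write $S_u=\sum_{v\in\mathrm{ch}(u)}x_v$. Initially all credits are zero.

The $j$th token of $v$ represents the demand for a $j$th server below $v$. Its mass is zero when it has no credit, and close to one when its credit is at least $\lambda w_v$.

### 3.2 Serving Requests

On a request, we add credit to the first token of each non-root node on the path to the requested leaf. This may make $x$ incoherent. Whenever $S_u>x_u$, node $u$ collects a fixed rent from every token of its children, or whatever the token has left. It then hands the proceeds to its own tokens, starting with the first.

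> **Algorithm 1.** Serve a request in a credit tree.
>
> **Input:** A leaf $r$ and a credit tree.
> **Output:** The updated credit tree.
>
> Subroutine $\mathrm{TopUp}(v)$: set $a_{v,1}\leftarrow\max\{a_{v,1},\lambda_vw_v\}$.
>
> Subroutine $\mathrm{Collect}(u)$, with rent $\eta=\varepsilon w_u/8$:
> - Each token of each child of $u$ *pays* $\min\{a,\eta\}$ out of its credit $a$. Let $P$ be the total payment.
> - If $u\neq\mathit{root}$, then for $j=1,\dots,\lceil P/\eta\rceil$, *grant* $g_j=\min\{\eta,P-(j-1)\eta\}$ to the $j$th token of $u$ by setting $a_{u,j}\leftarrow\min\{a_{u,j}+g_j,\,Lw_u\}$.
>
> 1. Call $\mathrm{TopUp}(v)$ for every non-root node $v$ on the path from $r$ to the root.
> 2. While some inner node $u$ has $S_u>x_u$, call $\mathrm{Collect}(u)$, and then call $\mathrm{TopUp}(v)$ if $u$ has a child $v$ on the path.

Each operation keeps the credits of a node sorted. Let $x^t$ be the mass vector after request $t$. It is coherent and satisfies
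$$x^t_{r_t}\ge1-y(\lambda)\ge\frac{2k}{2k+1}. \tag{4}$$

**Example 1 (A collection).** Suppose that $u$ has three children, with positive credits $(5\eta,\eta/2)$, $(3\eta)$ and $(\eta/4)$. The payments total $P=11\eta/4$. The first three tokens of $u$ are granted $\eta$, $\eta$ and $3\eta/4$.

A single collection may touch many tokens. However, a request releases only about $B$ rents' worth of credit at each height, apart from what is passed between first tokens on its path. This gives an amortized bound.

**Theorem 1.** *Algorithm 1 always terminates. Over $T$ requests, it changes credits $O(DBT)$ times at each height and takes total time $O(TD^3\log k)$.*

To bound the cost, we compare the credit tree with an offline solution that has $N_v$ servers below $v$. Call the first $N_v$ tokens of $v$ *covered*. Top-ups affect only covered tokens, and collections never increase the total uncovered credit.

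**Example 2 (Uncovered credit).** Continuing Example 1, suppose that the offline solution has one server below each of the first two children and none below the third. The uncovered tokens of the children lose $\eta/2+\eta/4$. The uncovered tokens of $u$ gain at most $3\eta/4$.

We relate credit to movement as follows. When an operation changes $x_v$ by $\xi$, it does *work* $w_v|\xi|$. For a collection, let $\mathit{out}$ be the work done by its payments and $\mathit{in}$ the work done by its grants, with $\mathit{in}=0$ at the root. Its *leak* is $(\mathit{out}-\mathit{in})^+$. Leak at the root is paid for by uncovered credit. Elsewhere, the condition $S_u>x_u$ keeps the leak small.

**Theorem 2.** *The total leak $W$ of all collections satisfies $W\le4L\cdot\mathrm{OPT}+\Lambda$. At each height, the total work of all mass increases is at most $W+\Lambda$.*

### 3.3 Smoothing

Summing Theorem 2 over heights gives the ratio $O(D\log k)$. The factor $D$ arises because mass can oscillate along a long chain of nodes that each hold almost all of their parent's mass. We suppress this by maintaining a coherent vector $z\ge x$ that changes only when it must. Initially $z^0=x^0$.

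> **Algorithm 2.** Update the smoothed vector.
>
> **Input:** $z=z^{t-1}$ and $x=x^t$.
> **Output:** $z=z^t$.
>
> For each inner node $u$, in order of decreasing height:
> 1. *Raise* $z_v$ to $x_v$ for each child $v$ with $z_v<x_v$.
> 2. While $\sum_{v\in\mathrm{ch}(u)}z_v>z_u$, choose a child with $z_v>x_v$ and *lower* $z_v$ until it equals $x_v$ or the sum equals $z_u$.

Step 2 is always possible, because $S_u\le x_u\le z_u$. The output of the fractional algorithm is
$$f^t=\Bigl(1+\frac1{2k}\Bigr)z^t.$$
This vector is coherent and has $f^t_{\mathit{root}}=k+\frac12$. By (4), it also has $f^t_{r_t}\ge1$. Our rounding ignores changes below $\frac12$, so we measure movement through $\hat f_v=\max\{f_v,\frac12\}$.

**Theorem 3.** *The output satisfies*
$$\sum_{t=1}^T\|\hat f^t-\hat f^{t-1}\|=O(\min\{D,\log k\})\cdot(\mathrm{OPT}\log k+\Lambda).$$
*It can be maintained in total time $O(TD^4\log k)$, which also bounds the number of coordinate changes. Moreover, $\sum_{t,v}|f^t_v-f^{t-1}_v|=O(TD^3\log k)$.*

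*Remarks.* These bounds hold for every order of collections and every choice of children to lower. All credits are integer multiples of $\varepsilon$, and all computations are exact, so no numerical error accumulates over time.

## 4 A Rounding Scheme with Exponential Clocks

We map each coherent vector $f$ with $f_{\mathit{root}}=k+\frac12$ to a coherent integer vector $R$ with $R_{\mathit{root}}=k$. The map depends only on $f$ and on random numbers drawn during preprocessing. We first define it and show that it is stable, and then use it to move the servers.

### 4.1 The Rounding Rule

Each non-root node $v$ receives a *threshold* $\theta_v$, uniform on $[\frac14,\frac12]$, and a *clock* $E_v$, exponential with mean one. All of these are independent. Define the *gap* of any node by
$$q_v=\lfloor f_v\rfloor+1-f_v\in(0,1].$$
A non-root node is an *applicant* if $q_v<\theta_v$, and its *key* is $E_v/q_v$. Its *claim* $b_v$ is $\lfloor f_v\rfloor+1$ if it is an applicant, and $\lfloor f_v\rfloor$ otherwise.

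> **Algorithm 3.** Round a fractional vector.
>
> **Input:** A coherent $f$ with $f_{\mathit{root}}=k+\frac12$.
> **Output:** A coherent integer vector $R$.
>
> Set $R_{\mathit{root}}=k$. For each inner node $u$, in order of decreasing height:
> 1. Let $m=\bigl(\sum_{v\in\mathrm{ch}(u)}b_v-R_u\bigr)^+$.
> 2. Among the children of $u$, *reject* the $m$ applicants with the smallest keys.
> 3. Set $R_v=b_v-1$ for rejected children and $R_v=b_v$ for the others.

By induction, $R_u\ge\lfloor f_u\rfloor\ge\sum_{v\in\mathrm{ch}(u)}\lfloor f_v\rfloor$. Hence there are always at least $m$ applicants, and $R_v\in\{\lfloor f_v\rfloor,\lfloor f_v\rfloor+1\}$. In particular, the requested leaf receives a server. Also, $R_v=0$ whenever $f_v\le\frac12$.

The rule does not preserve expectations. What we prove is that $v$ is rounded down with probability at most $4q_v$. The constant does not grow with depth, for two reasons. If the applicants' gaps sum to less than one, the clocks pass the parent's bound to the children without loss. Otherwise, the bound holds whatever the parent does. This yields stability.

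**Theorem 4.** *Let $f$ and $f'$ be inputs to Algorithm 3 that differ only at a node $v$, and let $R$ and $R'$ be their roundings with the same random numbers. Then $R$ and $R'$ agree above height $h(v)$, and for each $h\le h(v)$,*
$$\mathbb E\sum_{u:\,h(u)=h}|R_u-R'_u|\le16\,|\hat f_v-\hat f'_v|.$$

### 4.2 Moving the Servers

We feed the changes of $f$ to the rounding one coordinate at a time. Each node keeps its applicant children in balanced search trees, so only the affected entries of $R$ are recomputed.

The vector $R$ describes $k$ *virtual servers*, which may wait at inner nodes. Each is paired with a real server. On a request, we choose a virtual server at the requested leaf and move its real partner there.

**Theorem 5.** *On every HST with $n$ leaves and depth $D$, this algorithm has expected cost*
$$O(\min\{D,\log k\})\cdot\bigl(\mathrm{OPT}\log k+k8^D\bigr).$$
*In particular, it is $O(\log^2k)$-competitive. After preprocessing in time $n\cdot\operatorname{poly}(D,\log n)$, it serves any $T$ requests in expected total time $O(TD^4\log k\log n)$.*

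### 4.3 General Metrics

Let $d$ be an $n$-point metric with nonzero distances in $[1,\Delta]$, where $\Delta\ge4$. Fakcharoenphol et al. [12] show how to sample, in polynomial time, an ultrametric of diameter $O(\Delta)$ that dominates $d$ and stretches each distance by $O(\log n)$ in expectation. By Section 2.2, this gives a random HST with $8^D=O(\Delta)$ whose metric $d'$ satisfies, for every pair of points,
$$d=O(d')\ \text{ always},\qquad \mathbb E[d']=O(\log n)\,d. \tag{5}$$

We run our algorithm on this tree. While few requests have arrived, we use only its top levels, which limits the dependence of the running time on $\Delta$.

**Theorem 6.** *On every such metric, there is a randomized online algorithm with expected cost*
$$O(\log^2k\log n)\cdot\mathrm{OPT}+O(k\Delta\log k\log\log\Delta).$$
*After polynomial preprocessing, it serves any $T\ge2$ requests in expected total time*
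$$O\bigl(T\log^4(\min\{T,\Delta\})\log k\log n\bigr),$$
*using words of $O(\log n+\log\min\{T,\Delta\})$ bits.*

## 5 Discussion

We have shown that the ratios of [5, 9] can be attained in polylogarithmic amortized time, with neither convex optimization nor an explicit distribution over configurations. The polynomial-time algorithms keep some advantages. Their time bounds hold for each request, the algorithm of [9] uses only $O(\log k)$ random bits on HSTs, and the algorithm of [18] avoids the factor $\log n$ on general metrics.

Two questions remain. First, can our time bound be made to hold for every request? One request can trigger collections throughout the tree, so this seems to require postponing rent within subtrees. Second, can the ratio be lowered at the same speed? The known lower bounds are $\Omega(\log k)$ on HSTs [13] and $\Omega(\log^2k)$ on general metrics [4], and we have not closed either gap.

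## A Deferred Proofs

### A.1 Proof of Theorem 1

**The function $y$.** Choose an integer $\ell=O(\log(kD))$ with $2^{-\ell}\le\varepsilon^2e^{-L}$. Set $Y_0=1$ and $Y_{i+1}=Y_i-d_i$ for $i<B$, where $d_i$ is $\varepsilon(1-\varepsilon)Y_i$ rounded down to a multiple of $2^{-\ell}$. Let $y$ interpolate linearly between the values $y(i\varepsilon)=Y_i$.

On the $i$th segment, $(1-\varepsilon)Y_i\le y\le Y_i$, so $-y'=d_i/\varepsilon\le y$. Therefore $y\ge e^{-L}$ and $2^{-\ell}\le\varepsilon^2Y_i$. This gives $-y'\ge(1-2\varepsilon)Y_i\ge(1-2\varepsilon)y$, proving (2).

Credits are multiples of $\varepsilon$, so masses are multiples of $2^{-\ell}8^{-D}$. The mass of a token can be computed in constant time from the table of the $Y_i$.

**Counting payments.** Consider any finite part of the execution that starts at the beginning and involves at most $T$ requests. Our bounds will not depend on its length, so they also prove termination. We count only positive payments.

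While a request is processed, call the first tokens of the non-root nodes on its path *pinned*, and all other tokens *free*. At the start of any collection, the pinned token of $v$ has credit at least $\lambda_vw_v$. So in a collection at a node $u$ on the path, the child's pinned token pays exactly $\eta$. If $u$ is not the root, its pinned token is granted exactly $\eta$. Collections off the path involve no pinned tokens.

The number $\lceil P/\eta\rceil$ of grants is at most the number of payments. Hence, in every collection, the grants to free tokens do not exceed the payments by free tokens, either in number or in total amount.

Let $U_h$ be the total amount, and $\nu_h$ the number, of payments by free tokens at height $h$, with $U_{-1}=\nu_{-1}=0$. Free credit at height $h$ comes from grants or from a token becoming unpinned. The latter happens at most once per request and contributes at most $L8^h$. Thus
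$$U_h\le U_{h-1}+L8^hT,\qquad\text{and so}\qquad U_h\le2L8^hT.$$
The rent at this height is $\varepsilon8^h$, so at most $2BT$ of these payments are full.

Every other payment empties a token. A free token with positive credit arises only through a grant or an unpinning. Therefore $\nu_h\le2BT+\nu_{h-1}+T$, which gives $\nu_h\le3DBT$ for $h<D$.

**Counting collections.** Let $C_h$ be the number of collections at height $h$, with $C_0=0$. At most $\nu_h$ collections at height $h+1$ have a free payer.

In any other collection at a node $u$ of that height, the only payer is the pinned token of a child $v$. Then $S_u<1$, so $u$ is not the root, and
$$1-y(a_{v,1}/w_v)=S_u>x_u\ge1-y(\lambda_u).$$
Hence $a_{v,1}>\lambda_uw_v=\lambda_vw_v+\eta$, and the collection reduces the *excess* $(a_{v,1}-\lambda_vw_v)^+$ by $\eta$.

The excess is at most $B\eta$ when a request starts. During the request it grows only through collections at $v$, by at most $\eta/8$ each. Therefore
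$$C_{h+1}\le\nu_h+BT+C_h/8,$$
and $C_h\le5DBT$ by induction.

At height $h$ there are at most $\nu_h+C_{h+1}$ payments and at most $T+C_{h+1}$ top-ups. There are no more grants at height $h$ than payments at height $h-1$. All three counts are $O(DBT)$.

**Implementation.** Each node stores $x_u$, $S_u$, the ordered list of its positive tokens, and the list of its children that have positive tokens. We also keep a list of the nodes with $S_u>x_u$. By induction, a node never has more positive tokens than leaves below it, so every stored number fits in $O(1)$ words.

A top-up takes constant time, and a collection takes time proportional to its number of payments. The total is $O(D^2BT)=O(TD^3\log k)$. ∎

### A.2 Proof of Theorem 2

For a collection at $u$, define $G=P-\eta S_u$, where $S_u$ is evaluated before the collection. We first show that $G$ essentially lies between the outgoing and incoming work.

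**Lemma 1.** *Every collection satisfies $G\ge(1-2\varepsilon)\,\mathit{out}$. If $u$ is not the root and $c$ is the amount of granted credit discarded because of the cap $Lw_u$, then the leak is at most $5\varepsilon\cdot\mathit{out}+y(L)\,c$.*

*Proof.* Let $w=w_u/8$, so that $\eta=\varepsilon w$. Consider a child token with credit $a$ and payment $p=\min\{a,\eta\}$. By (2) and (3), its work is
$$w\Bigl(y\bigl(\tfrac{a-p}w\bigr)-y\bigl(\tfrac aw\bigr)\Bigr)\le p\,y\bigl(\tfrac{a-p}w\bigr)\le e^{\varepsilon}p\,y\bigl(\tfrac aw\bigr).$$
Its contribution to $G$ is $p-\eta(1-y(a/w))$. If $a\ge\eta$, this equals $p\,y(a/w)$. Otherwise $p=a$, and by (3) it is at least $p-\eta a/w=(1-\varepsilon)p$. In both cases it is at least $(1-\varepsilon)p\,y(a/w)$. Summing over tokens gives
$$G\ge(1-\varepsilon)e^{-\varepsilon}\,\mathit{out}\ge(1-2\varepsilon)\,\mathit{out}.$$

Now suppose that the $j$th token of $u$ goes from credit $a_j$ to $a'_j=a_j+g_j-c_j$, where $c_j$ is discarded. By (2), its work is at least $(1-2\varepsilon)(g_j-c_j)\,y(a'_j/w_u)$. If $c_j>0$, then $y(a'_j/w_u)=y(L)$. Since $a'_j-a_j\le\varepsilon w_u$, we obtain
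$$\mathit{in}+y(L)\,c\ge(1-2\varepsilon)\sum_jg_j\,y(a'_j/w_u)\ge(1-3\varepsilon)\sum_jg_j\,y(a_j/w_u).$$
Because $g_j\le\eta$ and $x_u<S_u$ before the collection,
$$\sum_jg_j\,y(a_j/w_u)=P-\sum_jg_j\bigl(1-y(a_j/w_u)\bigr)\ge P-\eta x_u\ge G.$$
Thus $\mathit{in}+y(L)\,c\ge(1-5\varepsilon)\,\mathit{out}$. ∎

The next lemma is the only place where the offline solution enters.

**Lemma 2.** *The sum of $G$ over all collections at the root is at most $L\cdot\mathrm{OPT}$.*

*Proof.* Let $N_v$ be the number of servers of an optimal offline solution in the subtree of $v$. These servers are at leaves, so $N_u=\sum_{v\in\mathrm{ch}(u)}N_v$. Consider the uncovered credit
$$F=\sum_{v\ne\mathit{root}}\ \sum_{j>N_v}a_{v,j},$$
which starts at zero and is never negative.

On each request, let the offline solution move first. Changing $N$ to $N'$ raises $F$ by at most $L\|N-N'\|$, which is at most $L$ times the cost of the move. Afterwards $N_v\ge1$ along the request path, so top-ups do not change $F$.

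In a collection at $u$, the children have $N_u$ covered tokens in total, each paying at most $\eta$. Their uncovered tokens therefore lose at least $(P-\eta N_u)^+$.

If $u$ is not the root, its uncovered tokens gain at most $\sum_{j>N_u}g_j=(P-\eta N_u)^+$, so $F$ does not increase. If $u$ is the root, then $N_u=k<S_u$, and $F$ decreases by at least $P-\eta k\ge G$. ∎

*Proof of Theorem 2.* At height $h<D$, let $I_h$ be the total work of mass increases, $J_h$ the part of it done by top-ups, and $O_h$ the total work of mass decreases. Put $I_D=J_D=0$. Let $W_h$ be the total leak of collections at height $h$.

Non-root masses start at zero and $x^T$ is coherent, so $0\le I_h-O_h\le k8^h$. By the definition of leak, $O_h\le I_{h+1}-J_{h+1}+W_{h+1}$. Chaining these inequalities from height $h$ to the root gives
$$I_h+\sum_{h'>h}J_{h'}\le W+\Lambda. \tag{6}$$
This proves the second claim. It also gives $\sum_hO_h\le D(W+\Lambda)$. Since $I_0=J_0$, the case $h=0$ gives $\sum_hJ_h\le W+\Lambda$.

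Let $\Gamma$ be the total credit added by top-ups. Collections create no credit, so at most $\Gamma$ is discarded at caps. A top-up raises $a_{v,1}/w_v$ to at most $\lambda+1=L-2$. By (2) and (3),
$$\sum_hJ_h\ge0.9\,y(L-2)\,\Gamma\ge0.9\,e^{1.8}\,y(L)\,\Gamma\ge4\,y(L)\,\Gamma.$$

By Lemma 1, a collection at the root leaks at most $2G$. Summing over all collections and using Lemmas 1 and 2,
$$W\le2L\cdot\mathrm{OPT}+5\varepsilon\sum_hO_h+y(L)\,\Gamma\le2L\cdot\mathrm{OPT}+\Bigl(5\varepsilon D+\frac14\Bigr)(W+\Lambda).$$
Since $5\varepsilon D\le\frac14$, rearranging gives $W\le4L\cdot\mathrm{OPT}+\Lambda$. ∎

### A.3 Proof of Theorem 3

Extend $x^t$ and $z^t$ to real $t\in[0,T]$ by linear interpolation. Both remain coherent, and $S_u\le x_u\le z_u\le k$. Dots denote time derivatives, and all integrals are over $[0,T]$.

We use two properties of Algorithm 2. If $z_v$ increases in step $t$, then $z_v^t=x_v^t$, while $z_v^{t-1}\ge x_v^{t-1}$. Hence
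$$\dot z_v^+\le\dot x_v^+. \tag{7}$$
If a child of $u$ decreases in step $t$, then the children's sum equals $z_u$ after the step, and it was at most $z_u$ before. Hence
$$\sum_{v\in\mathrm{ch}(u)}\dot z_v\ge\dot z_u\qquad\text{whenever some child of $u$ is decreasing.} \tag{8}$$

Put $\varphi_v=\ln(1+z_v)$, $\mu_v=z_v/(1+z_v)$ and $\kappa=\ln(k+1)$. Define
$$V=\int\sum_{v\ne\mathit{root}}w_v\mu_v\dot z_v^+,\qquad H=\int\sum_{v\ne\mathit{root}}w_v\bigl(\varphi_{\mathrm{par}(v)}-\varphi_v\bigr)\dot z_v^+.$$
For non-root $v$, the coordinate $z_v$ starts at zero, so $\int\mu_v\dot z_v=z_v^T-\ln(1+z_v^T)\ge0$. The root coordinate is constant. Therefore
$$\int\sum_vw_v\mu_v\dot z_v^-\le V. \tag{9}$$
We bound $H$ in terms of $V$, and then $V$ in terms of $H$.

**Lemma 3.** $H\le\kappa(W+\Lambda)+V/8$.

*Proof.* For times in $(t-1,t)$, let $I_v$ and $O_v$ be the work of all increases and all decreases of $x_v$ during request $t$. Let $W_u$ be the leak of the collections at $u$ during that request. We have $I_{\mathit{root}}=0$, $w_v\dot x_v=I_v-O_v$, and $\sum_{v\in\mathrm{ch}(u)}O_v\le I_u+W_u$. Consequently,
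$$\sum_{v\in\mathrm{ch}(u)}I_v-I_u\le W_u+\frac{w_u}8\dot S_u.$$

By (7), $w_v\dot z_v^+\le I_v$. Since $\varphi_{\mathrm{par}(v)}\ge\varphi_v\ge0$, the integrand of $H$ is at most
$$\sum_{v\ne\mathit{root}}I_v\bigl(\varphi_{\mathrm{par}(v)}-\varphi_v\bigr)\le\sum_{u\text{ inner}}\varphi_u\Bigl(\sum_{v\in\mathrm{ch}(u)}I_v-I_u\Bigr)\le\sum_{u\text{ inner}}\varphi_u\Bigl(W_u+\frac{w_u}8\dot S_u\Bigr).$$
The terms containing $W_u$ integrate to at most $\kappa W$. For the others, integration by parts and $S_u\le z_u$ give
$$\int\varphi_u\dot S_u=\bigl[\varphi_uS_u\bigr]_0^T-\int\frac{S_u\dot z_u}{1+z_u}\le\kappa z_u^T+\int\mu_u\dot z_u^-.$$
Multiply by $w_u/8$, sum over $u$, and apply (1) and (9). ∎

**Lemma 4.** $V\le4H+\Lambda+V/4$.

*Proof.* Fix an inner node $u$ and let $M_u=\max_{v\in\mathrm{ch}(u)}z_v$. Partition $[0,T]$ into finitely many intervals, on each of which $z$ is linear and a fixed child $v^*$ attains the maximum. Let $A_u=\sum_{v\in\mathrm{ch}(u)\setminus\{v^*\}}\dot z_v^+$.

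Every child $v\ne v^*$ has $z_v\le z_u/2$, so
$$\varphi_u-\varphi_v\ge\frac{z_u-z_v}{1+z_u}\ge\frac{\mu_u}2.$$
It follows that
$$\sum_{u\text{ inner}}\frac{w_u}8\int\mu_uA_u\le2H. \tag{10}$$

By (8), $\dot z_{v^*}^-\le A_u+\dot z_u^-$. Since $\dot z_{v^*}^+=\dot M_u+\dot z_{v^*}^-$ and $\mu_v\le\mu_u$ for each child,
$$\sum_{v\in\mathrm{ch}(u)}\mu_v\dot z_v^+\le\mu_u\bigl(2A_u+\dot M_u+\dot z_u^-\bigr).$$
Integration by parts and $M_u\le z_u$ give
$$\int\mu_u\dot M_u=\bigl[\mu_uM_u\bigr]_0^T-\int\frac{M_u\dot z_u}{(1+z_u)^2}\le z_u^T+\int\mu_u\dot z_u^-.$$
Therefore
$$V\le\sum_{u\text{ inner}}\frac{w_u}8\Bigl(2\int\mu_uA_u+z_u^T+2\int\mu_u\dot z_u^-\Bigr),$$
and the lemma follows from (10), (1) and (9). ∎

*Proof of Theorem 3.* Lemmas 3 and 4 give $V\le16\kappa(W+\Lambda)+4\Lambda$. Separately, (7), Theorem 2 and $\mu_v\le1$ give $V\le D(W+\Lambda)$.

The coordinate $\hat f_v$ moves only while $f_v\ge\frac12$. At such times $z_v\ge\frac13$, so $\mu_v\ge\frac14$. Also, $|\dot f_v|\le\frac32|\dot z_v|$. By (9), the total movement of $\hat f$ is at most $12V$. The bound on $W$ in Theorem 2 now proves the first claim.

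For the running time, let $e_h$ be the number of pairs $(t,v)$ with $h(v)=h$ and $x_v^t\ne x_v^{t-1}$. By Theorem 1, $e_h=O(DBT)$. Let $s_h$ count the raises and lowerings at height $h$, with $s_D=0$. There are three kinds.

- A raise requires a change of $x_v$, so there are at most $e_h$ raises.
- A lowering that ends with $z_v=x_v$ requires a change of $x_v$ since the two were last equal. There are at most $e_h$ of these.
- Any other lowering ends the loop at the parent $u$. It requires that $z_u$ was lowered, or that a child of $u$ was raised, in the same step. There are at most $s_{h+1}+e_h$ of these.

Hence $s_h\le3e_h+s_{h+1}$, and $\sum_hs_h=O(D^3BT)=O(TD^4\log k)$.

We visit $u$ only if $z_u$ or the mass of one of its children has changed, and we keep such nodes in buckets by height. Each node stores the sum of its children's $z_v$ and the list of its children with $z_v>x_v$. The total time is then $O\bigl(TD+\sum_h(e_h+s_h)\bigr)$, as claimed.

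Finally, non-root coordinates start at zero, so (7) gives
$$\sum_{t,v}|z_v^t-z_v^{t-1}|\le2\sum_{t,v}(x_v^t-x_v^{t-1})^+.$$
Each credit change alters a mass by at most one. By Theorem 1, the right-hand side is $O(D^2BT)=O(TD^3\log k)$. ∎

### A.4 Proof of Theorem 4

Call a node $v$ *short* if $R_v=\lfloor f_v\rfloor$. We ignore ties that have probability zero.

**Lemma 5.** *For every input $f$ and every node $v$, $\Pr[v\text{ is short}]\le4q_v$.*

*Proof.* We use induction from the root, whose gap is $\frac12$. Let $v$ be a child of $u$. We may assume that $q_v<\frac14$. Then $v$ is always an applicant, and it is short exactly when it is rejected.

Condition on the thresholds of the children of $u$, and let $Q$ be the sum of the gaps of the applicants among them. The value $R_u$ is independent of these thresholds and of the children's clocks. In particular, $m$ is independent of the clocks. Coherence gives $\sum_{v'\in\mathrm{ch}(u)}b_{v'}\le f_u+Q$, so
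$$m\le(f_u+Q-R_u)^+<1+Q. \tag{11}$$
The applicants' keys are independent exponential variables whose rates are their gaps.

Suppose that $Q<1$. Then $m\le1$. If $m=1$, then (11) gives $R_u+1\le f_u+Q$, which forces $u$ to be short and $q_u\le Q$. By induction, $\Pr[m=1]\le4Q$. Node $v$ has the smallest key with probability $q_v/Q$, so it is rejected with probability at most $4q_v$.

Suppose that $Q\ge1$, and condition also on $m$. Reveal the rejected applicants in increasing order of their keys. Every applicant has gap below $\frac12$. So before each of the $m$ rejections, the applicants already rejected have total gap at most $(m-1)/2<Q/2$. By memorylessness, $v$ is the next to be rejected with probability at most $2q_v/Q$. Since $m\le2Q$, the total is at most $4q_v$. ∎

*Proof of Theorem 4.* Assume that $f_v<f'_v$, and let $u=\mathrm{par}(v)$. Entries of $R$ above height $h(v)$ do not depend on $f_v$. At height $h(v)$, only the children of $u$ can be affected.

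Raise $f_v$ continuously to $f'_v$. All intermediate vectors are coherent. Three kinds of events can occur.

1. *Node $v$ becomes an applicant.* If $m$ remains zero, then $R_v$ increases by one. Otherwise $m$ increases by one, and the rejected set gains either $v$ or one sibling. In the first case nothing changes. In the second, $R_v$ increases by one and the sibling's value decreases by one.

2. *The key of $v$ passes another key.* Either nothing changes, or a sibling replaces $v$ in the rejected set.

3. *The value $f_v$ reaches an integer $i$.* Just before this, $v$ is the applicant with the largest key. If it were rejected, all applicants would be, and we would have $R_u=i-1+\sum_{v'}\lfloor f_{v'}\rfloor$, where the sum is over siblings. This contradicts $R_u\ge\lfloor f_u\rfloor\ge i+\sum_{v'}\lfloor f_{v'}\rfloor$. So $v$ is not rejected, its claim remains $i$, and nothing changes.

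Thus $R'_v\ge R_v$, and the total change at height $h(v)$ is at most $2(R'_v-R_v)$. At lower heights, all claims and keys are unchanged. Changing a node's value by $j$ then changes its number of rejections by at most $j$. The same bound therefore holds at every lower height.

It remains to show that $\mathbb E[R'_v-R_v]\le8(\hat f'_v-\hat f_v)$. As a function of $f_v$, the expectation $\mathbb E[R_v]$ vanishes on $[0,\frac12]$. It is left-continuous at integers, by the third case above and bounded convergence. So it suffices to show that it is 8-Lipschitz on each interval $[i,i+1)$.

Let $f_v<f'_v$ lie in such an interval, with gaps $q>q'$. The applicant status of $v$ changes with probability at most $4(q-q')$. Otherwise $R_v$ changes only if $v$ is an applicant under both inputs and is rejected under $f$ but not under $f'$.

Condition on all random numbers except $E_v$, and suppose that $v$ is an applicant under both inputs. Then $m$ is the same for both. Node $v$ is rejected exactly when its key is below a value $K\in[0,\infty]$ determined by $m$ and the other keys. The two rejection probabilities are $\pi=1-e^{-qK}$ and $\pi'=1-e^{-q'K}$.

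By concavity, $\pi'\ge(q'/q)\pi$. The conditional probability of a change is therefore $\pi-\pi'\le(1-q'/q)\pi$. Removing the conditioning and applying Lemma 5 bounds this contribution by $(1-q'/q)\cdot4q=4(q-q')$.

The two contributions sum to $8(q-q')=8(f'_v-f_v)$, as required. ∎

### A.5 Proof of Theorem 5

**Single-coordinate updates.** To pass from $f^{t-1}$ to $f^t$, first apply the decreases in order of increasing height. Then apply the increases in order of decreasing height. The coordinatewise minimum of two coherent vectors is coherent, and this order keeps every intermediate vector coherent.

The resulting sequence is deterministic, so Theorem 4 applies to each update. For an update at $v$ with $\xi=|\hat f_v-\hat f'_v|$, summing over heights gives
$$\mathbb E\|R-R'\|=O(w_v\xi),\qquad \mathbb E\sum_u|R_u-R'_u|=O(D\xi). \tag{12}$$

**Finite precision.** By Appendix A.1, all values $f_v$, $\hat f_v$ and $q_v$ are multiples of $\delta=2^{-\ell}8^{-D}/(2k)$. In particular, $q_v\ge\delta$.

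Replace each threshold and clock by an $O(\beta)$-bit number that is within $2^{-\beta}$ of it, except with probability $2^{-\beta}$. Thresholds are rounded down. For a clock $E_v=-\ln U$ with $U$ uniform, the first $3\beta$ bits of $U$ suffice, and the computation takes time $\operatorname{poly}(\beta)$. Ties between keys are broken by node name. The resulting rounding is always coherent and satisfies $R_v\ge\lfloor f_v\rfloor$.

For a fixed $f$, the exact and finite roundings agree unless one of the following occurs:

- an approximation fails;
- some $\theta_v$ is within $2^{-\beta}$ of $q_v$;
- two keys are within $2^{1-\beta}/\delta$ of each other.

Keys are independent and have densities at most one, so the probability of disagreement is $O((nD)^22^{-\beta}/\delta)$. This is at most $\delta/\Lambda$ for a suitable $\beta=O(D+\log n)$.

An update with $\xi=0$ changes neither rounding. Any other update has $\xi\ge\delta$. By (1), disagreement before or after it adds at most $(2\delta/\Lambda)\cdot2\Lambda\le4\xi$ to either expectation in (12). Thus (12) also holds for the finite rounding, which is the one we use.

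**Cost.** Keep $R_u-\sum_{v\in\mathrm{ch}(u)}R_v$ virtual servers in a list at each node $u$. Initially all of them are at the root. When $R$ changes to $R'$, apply its decreases bottom-up and then its increases top-down. Each unit change moves one virtual server across one edge, and coherence ensures that a server is available. The distance moved is $\|R-R'\|$.

Let $\Phi$ be the sum of the distances between real servers and their virtual partners. Initially $\Phi\le\Lambda$. A virtual move increases $\Phi$ by at most its length, and a real move decreases $\Phi$ by exactly its length. The real cost is therefore at most the virtual cost plus $\Lambda$. The cost bound follows from (12) and Theorem 3.

**Time.** Each inner node stores the sum of its children's claims, and two balanced search trees holding its rejected and accepted applicants in key order. Keys are compared by cross-multiplication.

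When $f_v$ changes, we remove $v$ from its parent's trees. If it is now an applicant, we reinsert it consistently with the key order. We then move boundary applicants between the two trees until exactly $m$ are rejected. We repeat this last step, top-down, at every inner node whose value of $R$ has changed.

Each move of an applicant other than $v$ changes an entry of $R$. An update therefore takes time $O\bigl((1+\sum_u|R_u-R'_u|)\log n\bigr)$, including the moves of virtual servers.

By Theorem 3, there are $O(TD^4\log k)$ updates, and their values of $\xi$ sum to $O(TD^3\log k)$. By (12), the expected total time is $O(TD^4\log k\log n)$. Preprocessing builds the table for $y$, initializes $O(nD)$ nodes, and draws their random numbers. ∎

### A.6 Proof of Theorem 6

Sample an HST satisfying (5), and let $\mathrm{OPT}'$ be the offline optimum in it. Then $\mathbb E[\mathrm{OPT}']=O(\log n)\,\mathrm{OPT}$.

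Divide the requests into phases $i=0,1,\dots$, and put $D_i=\min\{2^i,D\}$. Phase $i$ lasts for $8^{D_i}$ requests if $D_i<D$, and forever if $D_i=D$. There are $O(\log(2D))$ phases.

The top $D_i$ levels form an HST of depth $D_i$ with at most $n$ leaves, whose lengths are scaled by $\sigma_i=8^{D-D_i}$. In phase $i$, we run a fresh copy of the algorithm on this tree, replacing each request by its ancestor at depth $D_i$. That ancestor then holds a virtual server, and we move its real partner to the actual request. All copies and ancestor tables are built during preprocessing.

For the analysis, let the virtual server travel down to the request and back. This costs at most $\sigma_i$ per request when $D_i<D$, and hence at most $8^D$ per phase. It costs nothing when $D_i=D$. Restarting the virtual servers at the root increases the potential $\Phi$ of Appendix A.5 by at most $\Lambda$ per phase.

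Projecting an optimal offline solution onto the truncated trees shows that the optima of the phases sum to at most $\mathrm{OPT}'$. The additive term of Theorem 5 in phase $i$ is $O(\sigma_ik8^{D_i}\log k)=O(\Lambda\log k)$. The expected cost in the tree is therefore
$$O(\log^2k)\cdot\mathrm{OPT}'+O\bigl(\Lambda\log k\log(2D)\bigr).$$
By (5), the cost in the original metric is larger by at most a constant factor. Taking the expectation over the tree and using $8^D=O(\Delta)$ proves the cost bound.

A phase $i\ge1$ is reached only if $T>8^{D_{i-1}}$, in which case $D_i\le2D_{i-1}\le2\log_8T$. Every phase that is reached thus has $D_i=O(\log\min\{T,\Delta\})$. The bounds on time and word size follow by applying Theorem 5 to each phase. ∎
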